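\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{df}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Image}{Im}
\def\endproof{$\hfill \square$}

\begin{document}
\title{The obstruction to extending abelian schemes and $p$-divisible groups over bases of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.} Let $X$ be a normal excellent scheme over $\mathbb{Z}_{(p)}$ and let $U$ be the complement of a closed subset of codimension at least two of its special fibre. We prove that an abelian scheme over $U$ extends to $X$ if and only if its $\ell$-adic Tate module extends and the conjugate filtration of its de Rham cohomology modulo $p$ splits locally on $X$. In characteristic $p$ this identifies the exact obstruction to Grothendieck's extension theorem. We prove a similar criterion for $p$-divisible groups over complete intersections. Over such rings we show that purity can fail in every dimension, even if $p$ does not lie in the cube of the maximal ideal.

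\section{Introduction}

Let $p$ and $\ell$ be distinct primes. For a $\mathbb{Z}_{(p)}$-scheme $Y$ we write $Y_0$ for the closed subscheme defined by $p$. If $Y=Y_0$, we write $\sigma$ for its absolute Frobenius, and for an $\mathcal{O}_Y$-module $E$ we set
\[ E^{(\sigma)}:=\sigma^*E. \]

Let $G$ be a $p$-divisible group over an $\mathbb{F}_p$-scheme $Y$. Let $H$ be the value on $Y$ of its contravariant Dieudonn\'e crystal. We set $\omega:=\Lie(G)^\vee$ and $L:=\Lie(G^\vee)$. These vector bundles form the Hodge sequence
\begin{equation}\label{Hodge}
0\to\omega\to H\to L\to 0.
\end{equation}
The maps $F:H^{(\sigma)}\to H$ and $V:H\to H^{(\sigma)}$ satisfy $\Ker F=\Image V=\omega^{(\sigma)}$ and $\Ker V=\Image F$. They give a second exact sequence, the \emph{conjugate sequence}
\begin{equation}\label{conj}
0\to L^{(\sigma)}\to H\to\omega^{(\sigma)}\to 0.
\end{equation}
Both sequences are compatible with base change and duality. They depend only on $G[p]$, and they exist for every truncated Barsotti--Tate group of level one (see \cite{BBM}, \cite{MW}). If $G=A[p^\infty]$ for an abelian scheme $A$, then $H=H^1_{dR}(A/Y)$.

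\begin{df}
An admissible pair $(X,U)$ consists of a normal, integral, noetherian, excellent $\mathbb{Z}_{(p)}$-scheme $X$ and an open subscheme $U$ such that each $x\in X\setminus U$ lies in $X_0$ and satisfies $\dim\mathcal{O}_{X_0,x}\ge 2$. An exact sequence of vector bundles on $U_0$ splits locally on $X$ if $X$ is covered by open subsets $W$ such that the sequence splits over each $W\cap U_0$.
\end{df}
The case $X=X_0$ is allowed, and nothing is assumed about ramification. Our main result is the following.

\begin{thm}\label{T1}
Let $(X,U)$ be an admissible pair and let $A$ be an abelian scheme over $U$. Then $A$ extends to an abelian scheme over $X$ if and only if the following two conditions hold:
\begin{enumerate}
\item[(i)] The Tate module $T_\ell(A)$ extends to a lisse $\mathbb{Z}_\ell$-sheaf on $X$.
\item[(ii)] The conjugate sequence of $A_{U_0}$ splits locally on $X$.
\end{enumerate}
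\end{thm}

Grothendieck \cite{G1} proved that over a normal base of characteristic $0$ condition (i) suffices. In characteristic $p$ it does not suffice even over the punctured plane (see \cite{FC}, Ch.~V, \S6). It still gives an extension in codimension one, by the criterion of N\'eron--Ogg--Shafarevich. Thus Theorem \ref{T1} solves the extension problem for all normal excellent schemes of characteristic $p$.

In mixed characteristic the first counterexample is due to Raynaud and Gabber (see \cite{dJO}, \S6). The classification of finite flat group schemes by Breuil modules (\cite{VZ1}, \cite{L}) led Vasiu and Zink \cite{VZ2} to an extension theorem for regular local rings $(R,\mathfrak{m})$ of small ramification, for instance those with $p\notin\mathfrak{m}^p$. Gabber and Vasiu \cite{GV} proved the corresponding theorem for $p$-divisible groups in all dimensions. For related results over smooth bases see \cite{BST}, \S4.1 and \cite{Ga}.

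Over an arbitrary normal base it was known that $A$ extends if the whole $p$-divisible group $A[p^\infty]$ does (see \cite{KP}, \S6). In the presence of (i), Theorem \ref{T1} shows that much less is needed.

\begin{cor}\label{C1}
In the situation of Theorem \ref{T1}, assume that (i) holds. Then $A$ extends to $X$ in each of the following two cases:
\begin{enumerate}
\item[(a)] The group scheme $A_{U_0}[p]$ extends to a truncated Barsotti--Tate group of level one over $X_0$.
\item[(b)] We have $\depth\mathcal{O}_{X_0,x}\ge 3$ for all $x\in X\setminus U$, and the bundles $\omega$ and $L$ of $A_{U_0}$ extend to vector bundles on $X_0$.
\end{enumerate}
\end{cor}

We also obtain a purity theorem in characteristic $p$. The composite $L^{(\sigma)}\to H\to L$ is the Hasse--Witt map. For an ideal $I$, let $I^{[p]}$ be the ideal generated by the $p$-th powers of its elements.

\begin{cor}\label{C2}
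Let $X$ be a smooth connected variety over a perfect field of characteristic $p$. Let $A$ be an abelian scheme over an open subset $U$ whose complement has codimension at least two. Assume that near each closed point $x\in X\setminus U$ the cokernel of the Hasse--Witt map of $A$ is annihilated by a regular function $h\notin\mathfrak{m}_x^{[p]}$. Then $A$ extends to $X$.
\end{cor}

Our method is not tied to abelian schemes. It applies to the following structures of Moonen and Wedhorn \cite{MW}, which occur in the de Rham cohomology of smooth proper families in any degree.

\begin{df}
An $F$-zip on an $\mathbb{F}_p$-scheme is a vector bundle $H$ with two finite filtrations by subbundles, a descending one $\Fil^\bullet$ and an ascending one $C_\bullet$, together with isomorphisms $(\gr^i)^{(\sigma)}\cong C_i/C_{i-1}$, where $\gr^i:=\Fil^i/\Fil^{i+1}$. Its conjugate sequences are the sequences
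\[ 0\to C_{i-1}\to C_i\to(\gr^i)^{(\sigma)}\to 0. \]
\end{df}
We set $\gr:=\bigoplus_i\gr^i$. The sequences (\ref{Hodge}) and (\ref{conj}) define an $F$-zip with $\gr^0=L$ and $\gr^1=\omega$.

\begin{thm}\label{T2}
Let $(X,U)$ be an admissible pair. Let $\pi:\Gamma\to X$ be a proper morphism from an integral scheme which is an isomorphism over $U$. Let $H$ be an $F$-zip on $\Gamma_0$ such that on each closed integral curve in a fibre of $\pi$ some $\gr^i$ has non-zero degree. If the conjugate sequences of $H|_{U_0}$ split locally on $X$, then $\pi$ is an isomorphism.
\end{thm}

Over complete intersections we can treat all $p$-divisible groups, and neither normality nor a monodromy condition is needed.

\begin{thm}\label{T3}
Let $R$ be a noetherian local complete intersection ring of residue characteristic $p$, in which $p$ is either zero or not a zero divisor. Assume that $\dim R/pR\ge 3$. A $p$-divisible group $G$ over the punctured spectrum $U$ of $R$ extends to $\Spec R$ if and only if the conjugate sequence of $G_{U_0}$ splits.
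\end{thm}

Purity for finite \'etale covers \cite{G2} and for flat cohomology \cite{CS} passes from regular rings to complete intersections. One may therefore hope that the ramification bound of \cite{VZ2} and \cite{GV} makes the splitting automatic in Theorem \ref{T3}. This is false.

\begin{thm}\label{T4}
For every prime $p$ and every $d\ge 2$ there exist a complete local complete intersection ring $(R,\mathfrak{m})$ of dimension $d$, flat over $\mathbb{Z}_p$ and with $p\notin\mathfrak{m}^3$, and an abelian scheme $A$ over its punctured spectrum, such that neither $A$ nor $A[p^\infty]$ extends to $\Spec R$.
\end{thm}

Theorem \ref{T1} does not cover points of codimension two in a scheme of mixed characteristic. There condition (ii) is empty, and the example of Raynaud and Gabber shows that the statement would be false. In Theorem \ref{T3} the bound $3$ cannot be lowered: for odd $p$, the \'etale double cover of the punctured cone $xy=z^2$ over $\mathbb{F}_p$ defines a twist of $\mathbb{Q}_p/\mathbb{Z}_p$ which does not extend. We do not know whether the splitting in Theorem \ref{T3} is automatic when $p\notin\mathfrak{m}^2$ and $p$ is odd.

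The invariant $\chi$ of section 2 is the local Euler characteristic of Wahl \cite{W}. Its behaviour under Frobenius was studied by Langer \cite{La}. Comparing the two filtrations in order to bound all Frobenius pull backs is an idea familiar from Raynaud's vanishing theorem in \cite{DI}. The use of a graph closure in section 4 follows \cite{FC}, Ch.~V, \S6. The length estimate of section 5 goes back to Dutta \cite{Du}, and such estimates were applied to punctured spectra in \cite{DLM}. The last step of section 6 follows the constructions in \cite{dJO} and \cite{GV}, and the quadrics used there come from McCullough's ideals of large projective dimension \cite{Mc}.

\section{$F$-zips over surface singularities}

In this section $R$ is a normal noetherian local $\mathbb{F}_p$-algebra of dimension $2$, with residue field $k$ and punctured spectrum $X^*$. Let $\Sigma$ be an integral scheme with a proper morphism $\Sigma\to\Spec R$ which is an isomorphism over $X^*$. Its fibres have dimension at most one. Hence $H^2(\Sigma,-)$ vanishes on coherent sheaves.

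Let $E$ be a vector bundle on $\Sigma$. The $R$-module $H^0(\Sigma,E)$ is finitely generated and torsion free, and its double dual is $H^0(X^*,E)$. The module $H^1(\Sigma,E)$ is finitely generated and supported at the closed point. We can therefore define a non-negative integer
\[ \chi(E):=\length\big(H^0(X^*,E)/H^0(\Sigma,E)\big)+\length H^1(\Sigma,E). \]

\begin{lemma}\label{L1}
Let $0\to E'\to E\to E''\to 0$ be an exact sequence of vector bundles on $\Sigma$. Then $\chi(E)\le\chi(E')+\chi(E'')$. Equality holds if the sequence splits over $X^*$.
\end{lemma}
{\bf Proof:} Let $M',M,M''$ be the modules of sections of the three bundles over $\Sigma$, and let $N',N,N''$ be their modules of sections over $X^*$. Let $\bar M\subset M''$ and $\bar N\subset N''$ be the images of $M$ and $N$. We have an exact sequence
\[ 0\to N'/M'\to N/M\to\bar N/\bar M\to 0. \]
Computing the length of $N''/\bar M$ in two ways gives
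\[ \length\bar N/\bar M=\length N''/M''+\length M''/\bar M-\length N''/\bar N. \]
We also have an exact sequence
\[ 0\to M''/\bar M\to H^1(\Sigma,E')\to H^1(\Sigma,E)\to H^1(\Sigma,E'')\to 0. \]
Together these give $\chi(E)=\chi(E')+\chi(E'')-\length N''/\bar N$. If the sequence splits over $X^*$, then $\bar N=N''$. \endproof

\begin{prop}\label{P1}
Let $H$ be an $F$-zip on $\Sigma$ whose conjugate sequences split over $X^*$. Then each $\gr^i$ has degree zero on each closed integral curve $C$ in the closed fibre of $\Sigma$.
\end{prop}
{\bf Proof:} We pull back both filtrations by $\sigma^n$ and apply Lemma \ref{L1} to each of their steps. The filtration $C_\bullet$ gives the equality, and $\Fil^\bullet$ gives the inequality, in
\[ \chi\big(\gr^{(\sigma^{n+1})}\big)=\chi\big(H^{(\sigma^n)}\big)\le\chi\big(\gr^{(\sigma^n)}\big). \]
Thus $\chi(\gr^{(\sigma^n)})\le\chi(\gr)$ for all $n\ge 0$.

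Let $r_i$ be the rank of $\gr^i$ and let $d_i$ be its degree on $C$, computed over $k$. As $H^2(\Sigma,-)$ vanishes, the map $H^1(\Sigma,E)\to H^1(C,E|_C)$ is surjective for every vector bundle $E$. The Riemann--Roch theorem on $C$ therefore gives
\[ -p^nd_i-r_i\dim_kH^0(C,\mathcal{O}_C)\le\dim_kH^1\big(C,(\gr^i)^{(\sigma^n)}|_C\big)\le\chi(\gr) \]
for all $n$. Hence $d_i\ge 0$ for each $i$. On the other hand, the two filtrations give $\sum d_i=\deg H|_C=p\sum d_i$. So all $d_i$ are zero. \endproof

\section{Proof of Theorem \ref{T2}}

All schemes in this section are excellent. In particular their normalizations are finite and the dimension formula holds. A finite surjection of proper integral curves multiplies degrees by a positive integer. We can therefore replace $\Gamma$ by its normalization.

Let $Z\subset X\setminus U$ be the closed set over which the fibres of $\pi$ have positive dimension. By Zariski's main theorem, $\pi$ has connected fibres and is an isomorphism over $X\setminus Z$. We assume that $Z$ is not empty and derive a contradiction.

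Let $x$ be a generic point of $Z$. We replace $X$ by $\Spec\mathcal{O}_{X,x}$. Now $\pi$ is an isomorphism over $X\setminus\{x\}$, which we regard as an open subscheme of $\Gamma$. The closed fibre $\Gamma_x$ has no isolated point, and the conjugate sequences split over $U_0$.

\begin{lemma}\label{L2}
There is an irreducible component $Y$ of $X_0$ such that the closure $Y'$ of $Y\setminus\{x\}$ in $\Gamma$ meets $\Gamma_x$ in a set of positive dimension.
\end{lemma}
{\bf Proof:} If $X=X_0$ we take $Y=X$. Otherwise $\dim X\ge 3$. Let $\Gamma'$ be the closure of $X_0\setminus\{x\}$ in $\Gamma$. As sets we have $\Gamma_0=\Gamma'\cup\Gamma_x$. Since $\pi$ is proper, $\Gamma'\cap\Gamma_x$ is not empty. Suppose that it has dimension zero, and let $y$ be one of its points. Then the punctured spectrum of $\mathcal{O}_{\Gamma,y}/(p)$ is the disjoint union of two non-empty closed subsets, namely the traces of $\Gamma'$ and of $\Gamma_x$.

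By the dimension formula, $\dim\mathcal{O}_{\Gamma,y}=\dim X\ge 3$. This ring is normal and excellent, so its completion is a domain. Grothendieck's connectedness theorem (\cite{G2}, Exp.~XIII, Thm.~2.1) says that the quotient of a complete noetherian local domain of dimension at least $3$ by one non-unit has connected punctured spectrum. Hence the punctured spectrum of $\widehat{\mathcal{O}}_{\Gamma,y}/(p)$ is connected. It surjects onto that of $\mathcal{O}_{\Gamma,y}/(p)$, which is a contradiction. \endproof

\medskip
We give $Y$ and $Y'$ their reduced structures, and we choose a closed integral curve $C\subset Y'\cap\Gamma_x$ with generic point $\eta$.

We first extend the splittings. Let $\tilde Y\to Y$ be the normalization and let $\tilde Y^*$ be the inverse image of $Y\setminus\{x\}$. Let $\tilde z\in\tilde Y$ lie over a point $z\notin U$. The dimension formula and the fact that $\mathcal{O}_{X,z}$ is a catenary domain give
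\[ \dim\mathcal{O}_{\tilde Y,\tilde z}=\dim\mathcal{O}_{Y,z}=\dim\mathcal{O}_{X_0,z}\ge 2. \]
Homomorphisms of vector bundles on a normal scheme extend uniquely across closed subsets of codimension at least two. Hence the conjugate sequences of the pull back of $H$ split over all of $\tilde Y^*$.

Next we construct a surface through $C$. Let $f$ be a non-zero element of the maximal ideal of $\mathcal{O}_{Y,x}$. Let $\mathfrak{q}$ be maximal among the prime ideals of $\mathcal{O}_{Y',\eta}$ which do not contain $f$. The noetherian local domain $\mathcal{O}_{Y',\eta}/\mathfrak{q}$ is not a field, but it becomes one when $f$ is inverted. So it has dimension one. Let $\Sigma_1\subset Y'$ be the integral closed subscheme defined by $\mathfrak{q}$, and let $Y_1\subset Y$ be its image. Then $C\subset\Sigma_1$, and $\Sigma_1\to Y_1$ is birational and is an isomorphism over $Y_1\setminus\{x\}$. By the dimension formula,
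\[ \dim Y_1=\dim\mathcal{O}_{\Sigma_1,\eta}+\dim C=2. \]

We choose an integral closed subscheme of $\tilde Y$ with image $Y_1$, and we denote its normalization by $Y_2$. It is finite over $Y_1$, and its local rings at closed points have dimension two. Let $\Sigma_2$ be the reduced closure in $\Sigma_1\times_{Y_1}Y_2$ of the set of non-closed points of $Y_2$. The morphism $\Sigma_2\to\Sigma_1$ is finite and surjective. So there is an integral curve $C_2\subset\Sigma_2$ which maps onto $C$, and it lies over a closed point $y_2\in Y_2$.

The punctured spectrum of $\mathcal{O}_{Y_2,y_2}$ maps to $\tilde Y^*$, so the conjugate sequences split over it. Proposition \ref{P1} applies to the base change of $\Sigma_2$ to $\mathcal{O}_{Y_2,y_2}$. It shows that all $\gr^i$ have degree zero on $C_2$, and hence on $C$. This contradicts the hypothesis on $H$, and Theorem \ref{T2} follows. \endproof

\section{Proof of Theorem \ref{T1}}

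If $A$ extends to $X$, then (i) holds, and (\ref{conj}) extends to an exact sequence of vector bundles on $X_0$. This sequence splits over each affine open subset, so (ii) holds.

Conversely, we assume (i) and (ii). We will use that a homomorphism between the generic fibres of two abelian schemes over a normal noetherian integral base extends uniquely (\cite{FC}, Ch.~I, Prop.~2.7).

Let $B:=(A\times_UA^\vee)^4$. By duality, $B$ satisfies (i) and (ii). By Zarhin's trick the generic fibre of $B$ has a principal polarization, and this extends to $B$. We set $N:=\ell^2$. By (i) there is a connected finite \'etale Galois cover $X'\to X$ such that $B$ acquires a level $N$ structure over the inverse image $U'$ of $U$. The pair $(X',U')$ is admissible.

Let $\mathcal{M}$ be the fine moduli scheme over $\mathbb{Z}_{(p)}$ of principally polarized abelian schemes with level $N$ structure and of the same relative dimension as $B$. It is quasi-projective, and the determinant of the bundle $\omega$ of the universal abelian scheme is ample on it (\cite{FC}, Ch.~V, Thm.~2.5). Let $\Gamma\subset X'\times\mathcal{M}$ be the reduced closure of the graph of the classifying morphism $U'\to\mathcal{M}$. The projection
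\[ \pi:\Gamma\to X' \]
is separated and of finite type, and it is an isomorphism over $U'$.

We check that $\pi$ is proper. Let $K$ be the function field of $X'$. By the valuative criterion, it suffices to consider a discrete valuation ring $O$ with fraction field $K$ and a morphism $\Spec O\to X'$ which extends the generic point. By (i) the Tate module $T_\ell(B_K)$ is unramified at $O$. Hence $B_K$ has good reduction over $O$ (\cite{BLR}, \S7.4, Thm.~5). The polarization and the level structure extend over $O$. This gives the required lift $\Spec O\to\Gamma$.

The universal abelian scheme defines an $F$-zip on $\Gamma_0$. A closed integral curve in the fibre of $\pi$ over a point $x$ is a proper curve in $\mathcal{M}_{k(x)}$. So $\gr^1=\omega$ has positive degree on it. By Theorem \ref{T2}, $\pi$ is an isomorphism.

Thus $B_{U'}$ extends to a principally polarized abelian scheme over $X'$. The Galois descent datum extends as well, and it is effective because it preserves the polarization. We obtain an abelian scheme $\mathcal{B}$ over $X$ which extends $B$. The projector of $B$ onto its first factor extends to an idempotent endomorphism $e$ of $\mathcal{B}$. The group scheme $\Ker(1-e)$ is a direct factor of $\mathcal{B}$. It is therefore an abelian scheme, and it extends $A$. \endproof

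\subsection{Proof of Corollary \ref{C1}}

Let $W\subset X$ be an affine open subset. In case (a) the conjugate sequence extends to an exact sequence of vector bundles on $W_0$, and so it splits. In case (b) its class lies in $H^1(W\cap U_0,E)$, where $E$ is a vector bundle on $W_0$. This group equals $H^2_{W\setminus U}(W_0,E)$, which vanishes by the assumption on the depth. In both cases Theorem \ref{T1} applies. \endproof

\subsection{Proof of Corollary \ref{C2}}

Condition (i) holds by the purity theorem of Zariski and Nagata. It suffices to check (ii) near a closed point $x\in X\setminus U$.

We choose an affine neighbourhood $W$ of $x$ such that $h$ is defined on $W$ and annihilates the cokernel of the Hasse--Witt map over $W\cap U$. After shrinking $W$, there are \'etale coordinates $t_1,\ldots,t_d$ on $W$ which generate $\mathfrak{m}_x$. We set $\partial_i:=\partial/\partial t_i$. Let $\mathfrak{a}\subset\mathcal{O}(W)$ be the ideal of those $a$ for which there is a linear map $\rho:H\to L^{(\sigma)}$ over $W\cap U$ whose restriction to $L^{(\sigma)}$ is the multiplication by $a$.

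The Hasse--Witt map $\phi:L^{(\sigma)}\to L$ is generically an isomorphism. So it is injective, and its image contains $hL$. Composing $H\to L$ with $\phi^{-1}\circ h$ shows that $h\in\mathfrak{a}$.

The Gauss--Manin connection $\nabla$ on $H$ preserves the subbundle $L^{(\sigma)}=\Image F$. If $a$ and $\rho$ are as above, then
\[ \nabla_{\partial_i}\circ\rho-\rho\circ\nabla_{\partial_i}:H\to L^{(\sigma)} \]
is linear, and its restriction to $L^{(\sigma)}$ is the multiplication by $\partial_i(a)$. Thus $\mathfrak{a}$ is stable under all $\partial_i$.

As $h\notin\mathfrak{m}_x^{[p]}$, the Taylor series of $h$ at $x$ contains a monomial $\prod t_i^{n_i}$ with all $n_i<p$. Then $(\prod\partial_i^{n_i})(h)$ is an element of $\mathfrak{a}$ which does not vanish at $x$. The conjugate sequence splits after this element is inverted, so (ii) holds. \endproof

\section{$F$-zips over complete intersections}

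Let $R$ and $U$ be as in Theorem \ref{T3}. Then $T:=R/pR$ is a complete intersection of dimension $\delta\ge 3$ with punctured spectrum $U_0$. For a vector bundle $E$ on $U_0$ we write $H^i(E):=H^i(U_0,E)$. We have $H^0(\mathcal{O})=T$ and $H^1(\mathcal{O})=0$.

The module $H^0(E)$ is finitely generated, and $H^1(E)$ has finite length. To see this we may assume that $T$ is complete. Let $M$ be a finitely generated module which extends $E$. For $i<\delta$ the local cohomology module $H^i_{\mathfrak{m}}(M)$ is Matlis dual to $\mathrm{Ext}_T^{\delta-i}(M,T)$, which has finite length. The cases $i=1,2$ give the two claims. The same argument applies to vector bundles on $U$.

\begin{lemma}\label{L3}
Let $E$ be a vector bundle on $U_0$. Then the following two properties hold:
\begin{enumerate}
\item[(i)] We have $\length H^1(E^{(\sigma)})\ge p^\delta\length H^1(E)$.
\item[(ii)] If $H^1(E^{(\sigma)})=0$, then the map $H^0(E)^{(\sigma)}\to H^0(E^{(\sigma)})$ is an isomorphism.
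\end{enumerate}
\end{lemma}
{\bf Proof:} By flat base change we may assume that $T=S/(f_1,\ldots,f_c)$, where $S=k[[x_1,\ldots,x_n]]$, the $f_j$ form a regular sequence, and $n-c=\delta$. We set $T':=S/(f_1^p,\ldots,f_c^p)$. The Frobenius of $T$ factors as
\[ T\overset{\varphi}{\longrightarrow}T'\twoheadrightarrow T, \]
where $\varphi$ is a base change of the Frobenius of $S$. Thus $\varphi$ is flat, and its closed fibre has length $p^n$. Let $E':=\varphi^*E$, a vector bundle on the punctured spectrum of $T'$. By flat base change,
\begin{equation}\label{bc}
H^i(E')=T'\otimes_{\varphi,T}H^i(E).
\end{equation}

The ring $T'$ is flat over $D:=\mathbb{F}_p[z_1,\ldots,z_c]/(z_1^p,\ldots,z_c^p)$ via $z_j\mapsto f_j$, and $T'\otimes_D\mathbb{F}_p=T$. Hence for each finite $D$-module $N$, the sheaf $E'\otimes_DN$ has a filtration with $\length N$ graded pieces, all isomorphic to $E^{(\sigma)}$. Taking $N=D$ and using (\ref{bc}), we get
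\[ p^n\length H^1(E)=\length H^1(E')\le p^c\length H^1(E^{(\sigma)}). \]
This proves (i).

If $H^1(E^{(\sigma)})=0$, then $H^1(E'\otimes_DN)=0$ for all finite $N$. So the functor $N\mapsto H^0(E'\otimes_DN)$ is exact. Applying it to a finite presentation of $\mathbb{F}_p$ gives $H^0(E')\otimes_D\mathbb{F}_p=H^0(E^{(\sigma)})$. Together with (\ref{bc}) this proves (ii). \endproof

\begin{prop}\label{P2}
Let $H$ be an $F$-zip on $U_0$ whose conjugate sequences split. Then all the bundles $\gr^i$ are free.
\end{prop}
{\bf Proof:} The splittings give $H\cong\gr^{(\sigma)}$. From Lemma \ref{L3} (i) and the filtration $\Fil^\bullet$ we obtain
\[ p^\delta\length H^1(\gr)\le\length H^1(H)\le\length H^1(\gr). \]
Thus $H^1(\gr)=H^1(H)=0$. We set $M_i:=H^0(\gr^i)$ and $M:=\bigoplus M_i$. The vanishing of $H^1(\gr)$ implies that $H^0(H)$ has a filtration with graded pieces $M_i$. By Lemma \ref{L3} (ii) we also have $H^0(H)\cong M^{(\sigma)}$.

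If $N=H^0(E)$ for a vector bundle $E$ of rank $r$ on $U_0$, let $I(N)$ be the Fitting ideal $\Fitt_r(N)$. It is the unit ideal on $U_0$. For $j<r$ the ideal $\Fitt_j(N)$ vanishes on $U_0$, and so it is zero. Therefore $N$ is free if and only if $I(N)=T$. The rules for Fitting ideals of direct sums, extensions and base changes give
\[ I(M)=\prod_iI(M_i)\subset I\big(H^0(H)\big)=I(M)^{[p]}. \]
As $I(M)\ne 0$, Nakayama's lemma forces $I(M)=T$. Hence $M$ is free, and so is each $M_i$. \endproof

\subsection{Proof of Theorem \ref{T3}}

The condition is necessary because $\Spec T$ is affine. For the converse we use two facts. They hold over $R$ and, in the same way, over $T$.

First, as the depth is at least two, restriction to $U$ is fully faithful on finite free $R$-modules. So morphisms between finite flat $R$-schemes extend uniquely from $U$. Moreover, a finite flat group scheme over $U$ extends to $R$ as soon as its coordinate algebra is a free $\mathcal{O}_U$-module.

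Second, we use purity for flat cohomology (\cite{CS}, Thm.~1.1.2): for a noetherian local complete intersection ring $(R',\mathfrak{n})$ and a commutative finite flat group scheme $B$ over it, $H^i_{\mathfrak{n}}(R',B)=0$ for $i<\dim R'$. Let $B$ and $B'$ be commutative finite flat group schemes over $R$. As $B'$ is syntomic over $R$, its local rings at closed points are complete intersections of dimension $\dim R\ge 3$. The case $i=2$ therefore gives:

\medskip\noindent
$(*)$ Each $B$-torsor over the scheme $B'_U$ extends to a $B$-torsor over $B'$.

\medskip
Assume that the conjugate sequence of $G_0:=G_{U_0}$ splits. By Proposition \ref{P2} the bundles $\omega$ and $L$ are free. We filter the coordinate algebra of the Frobenius kernel $G_0[F]$ by the powers of its augmentation ideal. The associated graded algebra is the quotient of $\mathrm{Sym}(\omega)$ by the $p$-th powers of the sections of $\omega$ (see \cite{Me}, Ch.~II). Its graded pieces are free and $H^1(\mathcal{O})=0$, so the coordinate algebra of $G_0[F]$ is free.

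The same argument applies to $G_0^\vee[F]$, with $L^\vee$ in place of $\omega$. The Cartier dual of $G_0^\vee[F]$ is $G_0[p]/G_0[F]$. Thus both $G_0[F]$ and $G_0[p]/G_0[F]$ extend to $T$. By $(*)$ over $T$, the torsor $G_0[p]\to G_0[p]/G_0[F]$ extends too. Hence the coordinate algebra of $G_0[p]$ is free.

Let $E$ be the coordinate algebra of $G[p]$. We claim that it is free. If $p=0$ in $R$, this has just been shown. Otherwise we use the exact sequence
\[ 0\to E\overset{p}{\longrightarrow}E\to E/pE\to 0. \]
We have $H^1(U_0,E/pE)=0$. So Nakayama's lemma gives $H^1(U,E)=0$, and then $H^0(U,E)/pH^0(U,E)=H^0(U_0,E/pE)$ is a free $T$-module. As $H^0(U,E)$ is finitely generated and has no $p$-torsion, it is a free $R$-module. Thus $G[p]$ extends to a finite flat group scheme $B_1$ over $R$.

Assume that $G[p^n]$ extends to $B_n$. The morphism $p:G[p^{n+1}]\to G[p^n]$ is a $G[p]$-torsor. By $(*)$ it extends to a $B_1$-torsor $j:B_{n+1}\to B_n$. The scheme $B_{n+1}$ is finite and flat over $R$. By full faithfulness the group law extends to it, and we obtain an exact sequence
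\[ 0\to B_1\to B_{n+1}\overset{j}{\longrightarrow}B_n\to 0. \]
The inclusions extend to homomorphisms $i:B_n\to B_{n+1}$ with $ij=p$ and $ji=p$. By induction on $n$, the exact sequences show that each $i$ is a closed immersion. The kernel of $p^n=i^nj^n$ on $B_{n+1}$ is then the kernel of the faithfully flat homomorphism $j^n:B_{n+1}\to B_1$. This kernel contains $B_n$ and has the same order, so it equals $B_n$. Therefore the $B_n$ form a $p$-divisible group over $R$ which extends $G$. \endproof

\section{Torsion sections with an isolated zero}

The proof of Theorem \ref{T4} rests on the following construction. For a column vector $z=(z_1,\ldots,z_r)$ we write $z^{(p)}:=(z_1^p,\ldots,z_r^p)$.

\begin{prop}\label{P3}
Let $(R,\mathfrak{m})$ be a complete noetherian local ring of residue characteristic $p$ and of depth at least two. Assume that $\mathfrak{m}$ has generators $z_1,\ldots,z_r$ such that
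\begin{equation}\label{cond}
p\,\mathfrak{m}\subset\mathfrak{m}\cdot(z_1^p,\ldots,z_r^p).
\end{equation}
Then there is an abelian scheme $A$ over the punctured spectrum $U$ of $R$ such that $A[p^\infty]$ does not extend to $\Spec R$.
\end{prop}
{\bf Proof:} Let $C=(c_{ij})$ be an $r\times r$ matrix of variables and let $\Lambda:=\mathbb{Z}_{(p)}[c_{ij}]$. Let $\tau$ be the endomorphism of $\Lambda\otimes\mathbb{Q}$ with $\tau(c_{ij})=c_{ij}^p$. Let $t=(t_1,\ldots,t_r)$ be a vector of variables. We define a vector $\lambda(t)$ of power series without constant terms by
\[ \lambda(t)=t+\frac1p\,C\cdot(\tau_*\lambda)\big(t^{(p)}\big)+\frac1p\,(\tau^2_*\lambda)\big(t^{(p^2)}\big). \]
By the functional equation lemma (\cite{H}, \S10.2), $\lambda$ is the logarithm of a commutative formal group law over $\Lambda$. For $C=0$ this law is a product of $r$ one dimensional laws of height two.

Modulo terms of degree larger than $p$, we have
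\[ [p](t)=\lambda^{-1}\big(p\lambda(t)\big)\equiv pt+(1-p^{p-1})\,Ct^{(p)}. \]
Modulo $p$, the series $[p](t)$ is a power series in $t^{(p)}$. We can therefore write
\begin{equation}\label{mult}
[p](t)=\Psi(C,t)\,pt+\big(C+\Theta(C,t)\big)\,t^{(p)},
\end{equation}
where $\Psi$ and $\Theta$ are matrices over $\Lambda[[t]]$ and $\Theta(C,0)=0$.

By (\ref{cond}) we have $pz=Dz^{(p)}$ for a matrix $D\in M_r(\mathfrak{m})$. Consider the map
\[ M_r(\mathfrak{m})\to M_r(\mathfrak{m}),\qquad C\mapsto-\Psi(C,z)D-\Theta(C,z). \]
It takes matrices which are congruent modulo $\mathfrak{m}^n$ to matrices which are congruent modulo $\mathfrak{m}^{n+1}$. So it has a fixed point. Specializing $C$ to this fixed point gives a formal group over $R$ in which $[p](z)=0$, by (\ref{mult}). Its special fibre has finite height. Hence its $p$-torsion is a finite flat group scheme $B$ over $R$. The vector $z$ defines a section $s\in B(R)$ which meets the zero section exactly at the closed point.

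By Raynaud's theorem (\cite{BBM}, Thm.~3.1.1), $B$ is a closed subgroup scheme of a projective abelian scheme $\mathcal{A}$ over $R$. The homomorphism $\mathbb{Z}/p\mathbb{Z}\to\mathcal{A}$ defined by $s$ is a closed immersion over $U$, and it is zero on the closed fibre. We set
\[ A:=\mathcal{A}_U/(\mathbb{Z}/p\mathbb{Z}). \]

Suppose that $A[p^\infty]$ extends to a $p$-divisible group $G$ over $R$. There is an isogeny $A\to\mathcal{A}_U$ whose two composites with the quotient map are $p$. As $\depth R\ge 2$, these isogenies induce homomorphisms $\alpha:\mathcal{A}[p^\infty]\to G$ and $\beta:G\to\mathcal{A}[p^\infty]$ with $\alpha\beta=p$ and $\beta\alpha=p$. So $\alpha$ is an isogeny, and $\Ker\alpha$ is a finite flat subgroup scheme of $\mathcal{A}[p]$.

Over $U$ the section $s$ gives an isomorphism $\mathbb{Z}/p\mathbb{Z}\to\Ker\alpha$. Again because $\depth R\ge 2$, it gives such an isomorphism over $R$. This is impossible, since $s$ is zero on the closed fibre. \endproof

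\subsection{Proof of Theorem \ref{T4}}

We start from the regular local ring
\[ R_1:=\mathbb{Z}_p[[x,y,a_1,\ldots,a_d,b_1,\ldots,b_d]]/(p-xy) \]
of dimension $r:=2d+2$. The $r$ variables form a regular system of parameters, which we denote by $z_1,\ldots,z_r$. Let $\mathfrak{n}$ be the maximal ideal of $R_1$. The ideal $\mathfrak{b}:=\mathfrak{n}\cdot(z_1^p,\ldots,z_r^p)$ is $\mathfrak{n}$-primary and is contained in $\mathfrak{n}^3$. We consider the quadrics
\[ q_1:=x^2,\qquad q_2:=y^2,\qquad q_{2+i}:=xa_i+yb_i\quad(1\le i\le d). \]

We choose $g_1,\ldots,g_{d+2}\in\mathfrak{b}$ successively so that
\[ p,\;q_1-g_1,\;\ldots,\;q_{d+2}-g_{d+2} \]
is a regular sequence. This is possible for the following reason. At each step the quotient by the elements already chosen is Cohen--Macaulay of positive dimension, so none of its associated primes contains $\mathfrak{b}$. By prime avoidance for cosets, some element of $q_j+\mathfrak{b}$ lies outside all these primes.

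Let $R:=R_1/(q_1-g_1,\ldots,q_{d+2}-g_{d+2})$. It is a complete intersection of dimension $d$, and $p$ is not a zero divisor in it. The quadratic form $xy$ is not a linear combination of the $q_j$ over $\mathbb{F}_p$. Hence $p=xy\notin\mathfrak{m}^3$.

In $R$ each $q_j$ belongs to $\mathfrak{b}R$, and we have the identities
\[ px=yq_1,\qquad py=xq_2,\qquad pa_i=yq_{2+i}-b_iq_2,\qquad pb_i=xq_{2+i}-a_iq_1. \]
So (\ref{cond}) holds. Proposition \ref{P3} gives an abelian scheme $A$ over the punctured spectrum such that $A[p^\infty]$ does not extend. Then $A$ does not extend either. \endproof

\begin{thebibliography}{BBM}

\bibitem[BBM]{BBM} P. Berthelot, L. Breen, W. Messing, {\it Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in Math. 930, Springer, 1982.

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, {\it N\'eron models}, Springer, 1990.

\bibitem[BST]{BST} B. Bakker, A. N. Shankar, J. Tsimerman, {\it Integral canonical models of exceptional Shimura varieties}, arXiv:2405.12392.

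\bibitem[CS]{CS} K. \v{C}esnavi\v{c}ius, P. Scholze, {\it Purity for flat cohomology}, Ann. of Math. 199 (2024).

\bibitem[DI]{DI} P. Deligne, L. Illusie, {\it Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).

\bibitem[dJO]{dJO} A. J. de Jong, F. Oort, {\it On extending families of curves}, J. Algebraic Geom. 6 (1997).

\bibitem[DLM]{DLM} H. Dao, J. Li, C. Miller, {\it On the (non)rigidity of the Frobenius endomorphism over Gorenstein rings}, Algebra Number Theory 4 (2010).

\bibitem[Du]{Du} S. P. Dutta, {\it Frobenius and multiplicities}, J. Algebra 85 (1983).

\bibitem[FC]{FC} G. Faltings, C.-L. Chai, {\it Degeneration of abelian varieties}, Springer, 1990.

\bibitem[G1]{G1} A. Grothendieck, {\it Un th\'eor\`eme sur les homomorphismes de sch\'emas ab\'eliens}, Invent. Math. 2 (1966).

\bibitem[G2]{G2} A. Grothendieck, {\it Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

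\bibitem[Ga]{Ga} F. Gatine, {\it Pointwise to global good reduction problems}, arXiv:2610.36291.

\bibitem[GV]{GV} O. Gabber, A. Vasiu, {\it Purity for Barsotti--Tate groups in some mixed characteristic situations}, Algebr. Geom. 8 (2021).

\bibitem[H]{H} M. Hazewinkel, {\it Formal groups and applications}, Academic Press, 1978.

\bibitem[KP]{KP} R. Krishnamoorthy, A. P\'al, {\it Rank 2 local systems and abelian varieties}, Selecta Math. 27 (2021).

\bibitem[L]{L} E. Lau, {\it Frames and finite group schemes over complete regular local rings}, Doc. Math. 15 (2010).

\bibitem[La]{La} A. Langer, {\it Intersection theory and Chern classes on normal varieties}, arXiv:2210.08766.

\bibitem[Mc]{Mc} J. McCullough, {\it A family of ideals with few generators in low degree and large projective dimension}, Proc. Amer. Math. Soc. 139 (2011).

\bibitem[Me]{Me} W. Messing, {\it The crystals associated to Barsotti--Tate groups: with applications to abelian schemes}, Lecture Notes in Math. 264, Springer, 1972.

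\bibitem[MW]{MW} B. Moonen, T. Wedhorn, {\it Discrete invariants of varieties in positive characteristic}, Int. Math. Res. Not. 2004, no. 72.

\bibitem[VZ1]{VZ1} A. Vasiu, Th. Zink, {\it Breuil's classification of $p$-divisible groups over regular local rings of arbitrary dimension}, Adv. Stud. Pure Math. 58 (2010).

\bibitem[VZ2]{VZ2} A. Vasiu, Th. Zink, {\it Purity results for $p$-divisible groups and abelian schemes over regular bases of mixed characteristic}, Doc. Math. 15 (2010).

\bibitem[W]{W} J. Wahl, {\it Second Chern class and Riemann--Roch for vector bundles on resolutions of surface singularities}, Math. Ann. 295 (1993).

\end{thebibliography}

\end{document}
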